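\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\slem}{\operatorname{sl}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\oH}{\mathrm{oH}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

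\begin{document}

\title[Deformations into the Meeks family]{Every triply periodic minimal
surface of genus three deforms into the Meeks family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Triply periodic minimal surfaces}
\subjclass[2020]{Primary 53A10}

\begin{abstract}
Chen and Weber placed Schwarz' H surfaces in a 2-parameter family of embedded
triply periodic minimal surfaces (TPMS) of genus three that lies outside the
Meeks family, and whose closure meets it in a 1-parameter family. We raise these
numbers to 5 and 4, which are the largest possible. Moreover, we prove this for
every embedded TPMS of genus three outside the Meeks family, assuming neither
symmetry nor non-degeneracy. It follows that the space of all embedded TPMS of
genus three is path connected. We also prove the uniqueness conjecture of Chen
and Weber for their family.
\end{abstract}

\maketitle

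\section{Introduction}

This paper deals with the space $\cT$ of all embedded triply periodic minimal
surfaces (TPMS) of genus three, and with the way its exotic members are attached
to the classical ones. By such a surface we mean a closed, connected, oriented
minimal surface of genus three embedded in a flat 3-torus. The torus may vary
during a deformation.

Meeks \cite{meeks} found a connected 5-parameter family $\cM\subset\cT$
containing Schwarz' P and D surfaces. Its members are those that admit a
translation exchanging their two sides. Schwarz' H surfaces and Schoen's gyroid
have no such translation. Chen and Weber \cite{oH} extended H to a 2-parameter
family $\oH$ outside $\cM$, and showed that its closure meets $\cM$ in a
1-parameter family. They found a second family with these properties in
\cite{oD}, and Chen \cite{chen} established 1-parameter deformations of the
gyroid and the Lidinoid. These global results all rely on symmetries.

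Without symmetries, 5-parameter families outside $\cM$ have been obtained
locally. Koiso, Piccione and Shoda \cite{kps} constructed them near surfaces
whose only Jacobi fields come from translations. Traizet \cite{traizet} and Chen
and Traizet \cite{towers} constructed them near catenoid and saddle tower
limits. These constructions do not tell where the families go, and they say
nothing about surfaces yet to be discovered.

Our main result applies to all of $\cT$. We will see that $\cT$ is a real
analytic set. In the statement, dimensions are counted up to similarities.

\begin{theorem}\label{thm:main}
The space $\cT$ has dimension $5$ at each of its points. For every connected
component $\cN$ of $\cT\setminus\cM$, the intersection $\overline\cN\cap\cM$ is
a semianalytic set of dimension $4$. In particular, $\cT$ is path connected:
every embedded TPMS of genus three can be deformed into Schwarz' P surface
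through embedded TPMS of genus three.
\end{theorem}

Thus the H surfaces belong to a connected 5-parameter family of non-Meeks
surfaces whose closure meets $\cM$ in a 4-parameter family, and so does the
gyroid. We do not claim that these families are smooth everywhere, and we do not
determine the number of components of $\cT\setminus\cM$.

By an independent argument we also settle \cite[Conjecture 4.3]{oH}. The
parameters are recalled in Section~\ref{sec:oH}.

\begin{theorem}\label{thm:oH}
For $|\alpha|<\beta$, the period condition of $\oH$ has exactly one solution
$\tau>\beta$. This solution is a real analytic function of $(\alpha,\beta)$.
\end{theorem}

\medskip

Let us explain the idea behind Theorem~\ref{thm:main}. The lattice of a TPMS
cannot be prescribed freely, as the H family shows when its prism becomes too
tall. We prescribe instead the \emph{fluxes} along the three independent cycles
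that close up in $\R^3$. We will show that a surface can follow any piecewise
analytic path of fluxes as long as it stays outside $\cM$. We then exhibit paths
that no non-Meeks surface can follow to the end.

This scheme of properness, openness and uniqueness near a boundary point is due
to Meeks, P\'erez and Ros \cite{mpr}. It was developed further by Lazard-Holly
and Meeks \cite{lhm} and by P\'erez, Rodr\'iguez and Traizet \cite{prt}, who
also obtain compactness only after removing the standard examples. Here we
control the area along a path by means of a vanishing theta constant. Theta
characteristics and period matrices were used for periodic minimal surfaces by
Pirola \cite{pirola} and Ejiri \cite{ejiri}. At the end of our paths we meet
Traizet's balance equation \cite{traizet,stacking}, which involves the gradient
of the Green function studied by Lin and Wang \cite{linwang}.

\medskip

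The sections are arranged in the following way.

Section~\ref{sec:flux} introduces the Weierstrass data and the flux map, and
computes the variation of the area.

In Section~\ref{sec:limits} we let branched values of the Gauss map collide. We
show that only Meeks surfaces can come close to a helicoid, a Riemann example or
a doubly periodic Scherk surface.

In Section~\ref{sec:exist} we deduce that paths of fluxes can be lifted.

Section~\ref{sec:traizet} analyzes paths along which one flux tends to zero, and
Section~\ref{sec:meeks} completes the proof of Theorem~\ref{thm:main}.

Theorem~\ref{thm:oH} is proved in Section~\ref{sec:oH}.

\section{Weierstrass Data and the Flux Map}\label{sec:flux}

A non-zero polynomial $P$ of degree at most $8$ has eight roots on the Riemann
sphere, if we count $\infty$ with multiplicity $8-\deg P$. Let
$\cP\subset\C^9$ be the set of those with eight distinct roots. On the curve
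$C\colon w^2=P(g)$ we consider
\begin{equation}\label{eq:weierstrass}
	\Phi=\big(1-g^2,\ i(1+g^2),\ 2g\big)^T\,\frac{dg}{w},\qquad X=\re\int\Phi .
\end{equation}
Then $g$ is the stereographic projection of the unit normal $N$. By
\cite{meeks}, every TPMS of genus three is of this form for a unique $P\in\cP$.
So we identify $\cT$ with the set of $P\in\cP$ for which the real periods of
$\Phi$ form a lattice $\Lambda$ and $X$ embeds $C$ into $\R^3/\Lambda$. We write
$\Sigma$ for the image and $\tilde\Sigma\subset\R^3$ for its connected lift.
Rotations and dilations form a 4-dimensional group acting on $\cP$ with finite
stabilizers. The dimensions $5$ and $4$ in Theorem~\ref{thm:main} therefore
correspond to $9$ and $8$ in $\cP$.

The Gauss curvature and the area are
\begin{equation}\label{eq:curvature}
	K=-\frac{4|P|}{(1+|g|^2)^4},\qquad A=2\int_\C\frac{(1+|g|^2)^2}{|P(g)|}.
\end{equation}
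We use the norm $\|P\|=\max|K|$ on $\C^9$. A dilation by $\kappa$ replaces $P$
by $P/\kappa^2$.

Reversing the normal replaces $P$ by $P^*(g)=g^8\overline{P(-1/\bar g)}$. Hence
a translation exchanges the sides of $\tilde\Sigma$ if and only if $P=P^*$.
Meeks \cite{meeks} proved that
\[
	\cM=\{P\in\cP: P=P^*\}
\]
is contained in $\cT$. This set is open in a totally real 9-dimensional subspace
of $\C^9$. It is connected, because multiple roots occur in that subspace in
real codimension two.

\medskip

For $P\in\cT$, let $\cK\subset H_1(C,\Z)$ be the rank three group of cycles with
vanishing real period. As $\Lambda$ preserves the sides of $\tilde\Sigma$, the
surface $\Sigma$ bounds, and $\int_\Sigma dx_j\wedge dx_k=0$. The forms $dx_j$
span the annihilator of $\cK$, so $\cK$ is Lagrangian. The vectors
$\im\int_\gamma\Phi$ with $\gamma\in\cK$ form the \emph{flux lattice}.

Let $\cW$ be the set of pairs $(P,a)$, where $P\in\cP$ and $a=(a_1,a_2,a_3)$ can
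be completed to a symplectic basis $(a,b)$ of $H_1(C,\Z)$. It is a covering
space of $\cP$. The \emph{flux map}
\[
	\cF\colon\cW\to GL_3(\C),\qquad
	\cF(P,a)=-i\Big(\int_{a_1}\Phi,\int_{a_2}\Phi,\int_{a_3}\Phi\Big)
\]
is a holomorphic map between manifolds of dimension $9$. We call $(P,a)$ a
\emph{marked surface} if $P\in\cT$ and $a$ is a basis of $\cK$. The set of
marked surfaces is denoted by $\cE$. On $\cE$ the matrix $F=\cF(P,a)$ is real,
and we put $Q=F^TF$.

Let $\omega=(\omega_1,\omega_2,\omega_3)^T$ be the holomorphic forms dual to
$a$, and let $\Omega$ be their matrix of $b$-periods. Then $Y=\im\Omega$ does
not depend on $b$. We refer to \cite{bl,mumford} for the classical facts on
theta functions used below. The class $L$ of a fiber of $g$ is a theta
characteristic with $h^0(L)=2$. By Riemann's theorems, there are
$\delta,\epsilon\in\{0,\frac12\}^3$ such that
\[
	\theta(x,\Omega)=\sum_{n\in\Z^3+\delta}
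	\exp\big(\pi i\,n^T\Omega n+2\pi i\,n^T(x+\epsilon)\big)
\]
is even and vanishes to order $h^0(L+x)$ at each point $x$ of the Jacobian. In
particular $\theta(0,\Omega)=0$, and the Hessian $H$ of $\theta$ at $x=0$ is not
zero.

\begin{proposition}\label{prop:area}
On $\cE$, the real periods of $b_1,b_2,b_3$ are the columns of $-FY$, and
\begin{equation}\label{eq:stress}
	S:=\int_\Sigma(I-NN^T)\,dA=FYF^T .
\end{equation}
The matrix $H$ is a non-zero multiple of $Q$. Along a differentiable path in
$\cE$,
\begin{equation}\label{eq:variation}
	\dot A=\tr(\dot FF^{-1}S).
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from $\Phi=iF\omega$. The entries of $S$ are the $L^2$
products of the forms $dx_j=\re\Phi_j$, so \eqref{eq:stress} is Riemann's
bilinear relation.

For $p,q\in C$ the class $L+p-q$ is effective, so
$\theta(\int_q^p\omega,\Omega)=0$. Letting $p\to q$ gives $\omega^TH\omega=0$.
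Up to a factor, the only quadratic relation among the components of $\Phi$ is
$\Phi^T\Phi=0$. Hence $H$ is a multiple of $Q$.

Now differentiate $\theta(0,\Omega)=0$ along the path. The heat equation gives
$\tr(Q\dot\Omega)=0$, and $\tr(Q\dot Y)=0$ because $Q$ is real. Since
$2A=\tr S=\tr(QY)$, we obtain $2\dot A=\tr(\dot QY)$, which is
\eqref{eq:variation}.
\end{proof}

\section{Collisions of Branched Values}\label{sec:limits}

In this section we show that non-Meeks surfaces with few short fluxes can
degenerate in only one way.

\begin{theorem}\label{thm:catenoid}
Let $P_n\in\cT\setminus\cM$ converge to $P_\infty\ne0$. Assume that, for every
$R$, the vectors of length at most $R$ in the flux lattice of $P_n$ are
collinear for large $n$. Then $P_\infty$ describes a catenoid. That is, after a
rotation it is a positive multiple of $g^4$.
\end{theorem}

The theorem follows from Propositions~\ref{prop:list} and~\ref{prop:slide}
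below. We first consider any sequence $P_n\in\cT$ with limit $P_\infty\neq0$.
Let $B$ be the set of multiple roots of $P_\infty$, and let $C^\circ$ be the
part of the curve $w^2=P_\infty(g)$ over the complement of $B$. It is either
connected or has two components exchanged by $w\mapsto-w$. We identify its
compact subsets with subsets of $C_n$ so that $\Phi_n\to\Phi_\infty$ smoothly.
Fix a component $C'$, and let $\Lambda_\infty$ be its group of real periods.

\begin{lemma}\label{lem:limit}
Normalize $X_n$ at a base point in $C'$. Then $\tilde\Sigma_n$ converges
smoothly on compact subsets of $\R^3$, with multiplicity one, to a connected,
properly embedded minimal surface $M$. The group $\Lambda_\infty$ is discrete,
it consists of the orientation preserving translations of $M$, and $X_\infty$
identifies $C'$ with $M/\Lambda_\infty$. A cycle of $C'$ with vanishing real
period lies in $\cK_n$ for large $n$.
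\end{lemma}

\begin{proof}
A non-flat, properly embedded minimal surface in $\R^3$ with $|K|\le1$ has an
embedded tubular neighborhood of a universal radius \cite{mrinfinity}. So a
subsequence of $\tilde\Sigma_n$ converges smoothly, with multiplicity one, to a
properly embedded minimal surface $M$. It contains the image of $X_\infty$,
which is complete and not flat. By the strong halfspace theorem \cite{hm}, $M$
is connected. Hence it equals this image, and the whole sequence converges.

The pair $(g,w)$ is determined by the germ of the oriented surface at a point.
This gives a map $M\to C'$ whose fibers are the orbits of $\Lambda_\infty$, and
which is invariant under all orientation preserving translations of $M$. A
non-flat minimal surface is not invariant under a line of translations, so
$\Lambda_\infty$ is discrete. For the same reason, non-zero vectors of
$\Lambda_n$ cannot tend to $0$, as their multiples would accumulate on such a
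line. This proves the last claim.
\end{proof}

\begin{corollary}\label{cor:closed}
The set $\cT$ is closed in $\cP$, and $\cK$ is locally constant on $\cT$. The
set $\cE$ is open and closed in $\cF^{-1}(GL_3(\R))$ and is a covering space of
$\cT$. In particular, $\cT$ is a real analytic subset of $\cP$.

A sequence in $\cT$ with $\|P_n\|=1$ and bounded area has a subsequence that
converges in $\cT$.
\end{corollary}

\begin{proof}
The first sentence is the case $B=\emptyset$ of the lemma. Where $\cF$ is real,
$X$ immerses $C$ into the torus $\R^3/FY\Z^3$, and being an embedding is an open
condition. The claims on $\cE$ follow. Finally, if the area is bounded, then
\eqref{eq:curvature} and Fatou's lemma show that a limit polynomial has no
multiple root.
\end{proof}

\begin{proposition}\label{prop:list}
Under the assumption on the flux lattices in Theorem~\ref{thm:catenoid}, $M$ is
a catenoid, a helicoid, a Riemann example or a doubly periodic Scherk surface.
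\end{proposition}

\begin{proof}
Let $\rho$ be the rank of $\Lambda_\infty$. Each cycle of $C'$ with vanishing
real period gives elements of $\cK_n$ with bounded flux. So for large $n$ the
image of $H_1(C')$ in $H_1(C_n)$ has rank at most $\rho+1\le4$. In particular
$B\ne\emptyset$. Hence $M/\Lambda_\infty$ is not compact, and $\rho\le2$.

If $\rho=0$, then $M$ has finite total curvature and at least two ends. By the
Jorge--Meeks formula, its genus and its number of ends add up to
$\deg g+1\le3$. So it has genus zero or exactly two ends, and is a catenoid by
\cite{lopezros} or \cite{schoen}.

If $\rho\ge1$, we use the description of the ends by Meeks and Rosenberg
\cite{mrdoubly,mrperiodic}. Either all ends are of Scherk type, or $\rho=1$ and
they are all planar or all helicoidal. In the latter cases the limit normals are
parallel, and they alternate because the surface separates.

At a Scherk end $\Phi$ has a simple pole. So in the first case $B$ consists of
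$k$ double roots, and $C^\circ$ is $C_n$ cut along $k$ disjoint curves. If
$k\le3$, then $C^\circ$ is connected of genus $3-k$, and the image of its
homology has rank $6-k$. If $k=4$, then $C'$ is a sphere with four punctures,
and the rank is $3$. It follows that $\rho=2$ and that $C'$ has genus zero.
Scherk's surfaces are the only such examples \cite{lhm}.

In the other cases we may assume $B=\{0,\infty\}$. The form $\Phi_3=2g\,dg/w$
has a simple pole at a helicoidal end, so both roots then have multiplicity
four. Thus $M$ is associate to the catenoid, embedded and periodic, hence a
helicoid. At a planar end $\Phi_3$ is regular while $\Phi$ has a multiple pole,
so both roots then have multiplicity three. Thus $C'$ is a torus with two planar
ends, and $M$ is a Riemann example \cite{mpr}.
\end{proof}

\begin{proposition}\label{prop:slide}
If $M$ is a helicoid, a Riemann example or a doubly periodic Scherk surface,
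then $P_n\in\cM$ for large $n$.
\end{proposition}

\begin{proof}
We need two properties of these surfaces.

First, each has a translation $h$ that exchanges its sides. For the Riemann
examples this holds because $P_\infty$ is, after a rotation, a real multiple of
$g^3(g-\lambda)(\lambda g+1)$ with $\lambda$ real, so that
$P_\infty=P_\infty^*$. The vector $v=2h\in\Lambda_\infty$ is not orthogonal to
any normal in $B$. For Scherk's surfaces we arrange this by adding a period to
$h$. Let $\jmath$ be the involution that $h$ induces on each component of
$C^\circ$. Then $N\circ\jmath=-N$.

Second, every bounded Jacobi field on a component of $C^\circ$ is a linear
function of $N$. Indeed, such a field extends across the punctures, and Montiel
and Ros \cite{montielros} proved that the nullity is three whenever all branched
values of the Gauss map lie on a great circle. Here the Gauss map either has
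degree one or is branched over $0,\infty,\lambda,-1/\lambda$.

Choose $v_n\in\Lambda_n$ with $v_n\to v$. Let $\Sigma_n^r$ be the part of
$\Sigma_n$ where the normal has distance at least $r$ from $B$. Fix $r>0$. By
Lemma~\ref{lem:limit}, the surface $\Sigma_n+v_n/2=\Sigma_n-v_n/2$ is, near
$\Sigma_n^r$, the normal graph of a function $u_n$ that tends smoothly to $0$.
We claim that there are $r_1,c>0$ such that, for each $r<r_1$ and all
sufficiently large $n$,
\begin{equation}\label{eq:maximum}
	\sup_{\Sigma_n^r}|u_n|\le c\,\mu_n,\qquad\text{where }
	\mu_n=\sup_{\Sigma_n^{r_1}}|u_n| .
\end{equation}

Choose $r_0$ so that $\langle N,v\rangle$ is bounded away from zero within
distance $r_0$ of $B$. The normal of $M$ omits $B$. So by Lemma~\ref{lem:limit}
there is $r_1<r_0$ such that, for large $n$, all points of $\Sigma_n$ within
ambient distance $2|v|$ of $\Sigma_n^{r_0}$ are interior to $\Sigma_n^{r_1}$.
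Let $E_n$ be the closure of $\Sigma_n\setminus\Sigma_n^{r_1}$. For $p\in E_n$,
the closed geodesic $X_n(p)+sv_n$, $0\le s\le1$, misses $\Sigma_n^{r_0}$. Hence
it crosses $\Sigma_n$ at angles bounded away from zero, at parameters
\[
	0=s_0<s_1<\dots<s_{2m}=1 .
\]
The last index is even because $\Sigma_n$ separates. By transversality, $m$ is
locally constant and $f_n=s_m-\frac12$ is smooth on $E_n$. Locally, $|v_n|f_n$
is the difference of two minimal graphs over $v_n^\perp$. By the maximum
principle, $|f_n|$ attains its maximum on $\partial E_n\subset\Sigma_n^{r_1}$.

The numbers $s_j$ are uniformly separated. For $p\in E_n\cap\Sigma_n^r$, they
form a subset of $\R/\Z$ that is invariant under $s\mapsto s+\frac12$ up to an
error $o(1)$. This shift must then increase the index by $m$, so $f_n\to0$ on
$E_n\cap\Sigma_n^r$. On this set, both $|f_n|$ and $|u_n|$ are therefore
comparable to the distance from $X_n(p)+v_n/2$ to $\Sigma_n$. For large $n$ the
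constants depend only on $|v|$ and on the bound for the angles. This proves
\eqref{eq:maximum}.

Suppose that $\mu_n>0$ along a subsequence. The function $u_n$ solves a linear
elliptic equation whose coefficients converge to those of the Jacobi operator.
By \eqref{eq:maximum}, a subsequence of $u_n/\mu_n$ converges to a bounded
Jacobi field $u\not\equiv0$ on $C^\circ$. For $p\in C^\circ$ there are points
$p_n\to\jmath(p)$ with $X_n(p)+u_n(p)N_n(p)=X_n(p_n)+v_n/2$ in the torus.
Equivalently,
\[
	X_n(p_n)-u_n(p)N_n(p)=X_n(p)+v_n/2 .
\]
As $N_n(p_n)\to-N(p)$, this gives $u_n(p_n)=(1+o(1))u_n(p)$. Hence
$u\circ\jmath=u$. But linear functions of $N$ are odd under $\jmath$, a
contradiction.

So $\mu_n=0$ for large $n$. By analyticity, $v_n/2$ is then a translation of
$\Sigma_n$, and it reverses the normal.
\end{proof}

\section{Existence of Deformations}\label{sec:exist}

We now show that the flux of a surface can be varied at will.

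\begin{theorem}\label{thm:open}
Every point of $\cE$ is isolated in its fiber of $\cF$, and the map
$\cF\colon\cE\to GL_3(\R)$ is open. Consequently $\cT$ has dimension $9$ at each
point.
\end{theorem}

The proof rests on the following compactness property.

\begin{proposition}\label{prop:compact}
A sequence of marked non-Meeks surfaces with bounded area, and with $F_n$ in a
compact subset of $GL_3(\R)$, has a subsequence that converges in $\cE$.
\end{proposition}

\begin{proof}
Dilate by $\kappa_n=\|P_n\|^{1/2}$. The polynomials then have norm one, and the
flux matrices become $\kappa_nF_n$. If $\kappa_n\to\infty$ along a subsequence,
all non-zero fluxes tend to infinity, and Theorem~\ref{thm:catenoid} gives a
catenoid in the limit. By Lemma~\ref{lem:limit}, its waist gives elements of
$\cK_n$ with bounded non-zero flux, a contradiction.

So $\kappa_n$ is bounded. By Corollary~\ref{cor:closed}, a subsequence of the
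dilated surfaces converges in $\cT$, and their flux lattices converge to a
lattice. Hence $\kappa_n$ is bounded away from zero, and only finitely many
markings occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Suppose that an irreducible component $Z$ of a fiber of $\cF$ meets $\cE$ and
has positive dimension. Then $Z\subset\cE$ by Corollary~\ref{cor:closed}. By
\eqref{eq:variation}, the area is constant on the regular part of $Z$, hence on
$Z$. The non-Meeks surfaces are dense in $Z$ because $\cM$ is totally real. So
$Z$ is compact by Proposition~\ref{prop:compact}. The coefficients of $P$ are
then constant on $Z$, which is impossible because $\cW\to\cP$ is a covering.

A holomorphic map between manifolds of equal dimension is finite and open near
an isolated point of a fiber. Both properties pass to the preimage of
$GL_3(\R)$, and together they give the dimension.
\end{proof}

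By a \emph{lift} of a path $F(t)$ we mean a continuous path in $\cE$ with flux
matrix $F(t)$.

\begin{corollary}\label{cor:lift}
Let $\cN$ be a component of $\cT\setminus\cM$, and let
$F\colon(0,1]\to GL_3(\R)$ be continuous and piecewise analytic. Assume that
$F(1)$ is the flux matrix of a marked surface in $\cN$, and that no $F(t)$ is
the flux matrix of a marked surface in $\overline\cN\cap\cM$. Then $F$ has a
lift consisting of surfaces in $\cN$. Every lift is analytic outside a discrete
set.
\end{corollary}

\begin{proof}
Let $x_0\in\cE$ lie over $F(t_0)$, and extend an analytic piece of $F$ to
complex $t$ near $t_0$. The equation $\cF(x)=F(t)$ imposes nine conditions on
ten variables, and $x_0$ is an isolated solution for $t=t_0$. So it defines a
complex curve near $(t_0,x_0)$, each branch of which has a parameter $s$ with
$t=t_0+s^m$. Hence lifts exist on either side of $t_0$, and every lift is
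analytic for $t\ne t_0$ near $t_0$.

The set $\cN$ is open in $\cT$, as analytic sets are locally connected. So a
maximal lift in $\cN$ is defined on an interval $(t_1,1]$. Suppose $t_1>0$.
Since $0\le S\le A\cdot I$, equation \eqref{eq:variation} gives
$|\dot A|\le cA$, and the area is bounded. By Proposition~\ref{prop:compact},
the lift is relatively compact in $\cE$. Its limit set at $t_1$ is connected and
lies in a discrete fiber, so it is a point. This point is a surface in
$\overline\cN\setminus\cM=\cN$. The lift therefore extends, a contradiction.
\end{proof}

\section{The Traizet Limit on the Square Torus}\label{sec:traizet}

Next we find paths that no non-Meeks surface can follow.

\begin{theorem}\label{thm:ray}
Let $\Xi$ be a real $3\times3$ matrix, and let
\[
	F(t)=\diag(1,1,t)+t^3\Xi,\qquad 0<t\le t_0 .
\]
Then every lift of $F$ contains a Meeks surface.
\end{theorem}

We begin with the balance equation that will appear in the limit. Let
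$\sigma,\zeta,\wp$ be the Weierstrass functions of the lattice $\Z[i]$. Recall
that $\zeta(q+\lambda)=\zeta(q)+\pi\bar\lambda$ for $\lambda\in\Z[i]$.

\begin{proposition}\label{prop:square}
If $\xi,\eta\in\C\setminus\Z[i]$ satisfy $\zeta(\xi)=\pi\eta$ and
$\zeta(\eta)=\pi\xi$, then
\[
	\xi+\bar\eta\in\Z[i]\qquad\text{and}\qquad\wp(\xi)\wp(\eta)\ne\pi^2 .
\]
\end{proposition}

\begin{proof}
The function $V(q)=q-\overline{\zeta(q)}/\pi$ is doubly periodic. With $q_0=\xi$
and $q_1=-\bar\eta$, the equations read
\begin{equation}\label{eq:balance}
	V(q_0)=V(q_1)=q_0+q_1=:v .
\end{equation}
We must show that $q_0\equiv q_1$ modulo $\Z[i]$ and that $|\wp(q_0)|\ne\pi$.

As a map from the torus to the sphere, $V$ has degree $-1$, as one sees at its
only pole. Its Jacobian is $1-|\wp|^2/\pi^2$. If $|\wp|>\pi$ at all preimages of
$v$, then there is only one preimage and we are done. So assume that $v$ has a
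preimage with $|\wp|\le\pi$.

Let $p=(1+i)/2$ and $f(u)=\zeta(p+u)-\zeta(p)$. Then
\[
	V(p+u)=u-\overline{f(u)}/\pi,\qquad
	f'(u)=-\wp(p+u)=\varpi^2\slem^2(\varpi u).
\]
Here $\slem$ is the lemniscatic sine, with $(\slem')^2=1-\slem^4$, and
$\varpi=\sqrt{\wp(1/2)}=2.622\ldots$. The number $k=\pi/\varpi^2$ lies between
$0.45$ and $0.46$. Every point of the torus with $|\wp|\le\pi$ can be written as
$p+u$, where $\varpi u=\int_0^\lambda(1-r^4)^{-1/2}dr$ and $|\lambda|^2\le k$.
Using $(1-r^4)^{-1/2}\le1+r^4$ for $0\le r^2\le k$, we get
\begin{equation}\label{eq:small}
	\varpi|v|\le\int_0^{\sqrt k}\Big(1+\frac{r^2}{k}\Big)(1+r^4)\,dr
	=\sqrt k\Big(\frac43+\frac{12}{35}k^2\Big)<1 .
\end{equation}

Next, $|\slem'|\le1+\frac12|\slem|^4$. As long as $|\slem x|\le\frac54|x|$ along
a ray from $0$, integration gives $|\slem x|\le|x|+0.245|x|^5$. By continuity,
both bounds hold for all $|x|\le1$. Hence
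\begin{equation}\label{eq:contract}
	\frac{|f(u)|}{\pi}\le\frac1k\Big(\frac13+\frac1{14}+\frac1{176}\Big)|u|
	\le0.92\,|u|\qquad\text{if }\varpi|u|\le1 .
\end{equation}

Write $q_j\equiv p+u_j$ with $\re u_j,\im u_j\in(-\frac12,\frac12]$, so that
$v\equiv u_0+u_1$. The expansion of $\zeta$ in cotangents gives
\[
	\re V(x+iy)=-\sum_{n\in\Z}\frac{\sin2\pi x}{\cosh2\pi(y+n)-\cos2\pi x}.
\]
So $\re v$ has the sign of $\sin(2\pi\re u_j)$ for both $j$. As $|v|<1$, there
are two possibilities. Either $\re u_0=\re u_1=\frac12$, or $\re u_0$ and
$\re u_1$ have the same sign, possibly zero, and add up to $\re v$. The same
holds for the imaginary parts, because $V(iq)=iV(q)$.

Suppose that the first possibility occurs, say for the real parts. Then
$q_j\equiv iy_j$ with $0<y_j<1$. On this interval
$|\wp(iy)|=\wp(y)\ge\varpi^2>\pi$, and $V(iy)=i(y-\zeta(y)/\pi)$ is injective.
The claim follows.

Otherwise $v=u_0+u_1$, and $\varpi|u_j|\le\varpi|v|<1$ by \eqref{eq:small}. Now
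\eqref{eq:balance} says that $u_1=-\overline{f(u_0)}/\pi$ and
$u_0=-\overline{f(u_1)}/\pi$. By \eqref{eq:contract}, $u_0=u_1=0$, and then
$\wp(q_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ray}]
Suppose that a lift contains no Meeks surface. A prime on a $3\times3$ matrix
will denote its upper left $2\times2$ block.

\smallskip\noindent\emph{Step 1: The shape of the surfaces.}
We have $F^{-1}=\diag(1,1,1/t)+O(t)$ and $\dot FF^{-1}=\diag(0,0,1/t)+O(t)$. So
\eqref{eq:variation} gives $\dot A\ge-cA$, and $A$ is bounded as $t\to0$. It
follows that $\kappa=\|P\|^{1/2}\to\infty$. Otherwise a sequence of the surfaces
dilated by $\kappa$ would converge in $\cT$ by Corollary~\ref{cor:closed}, while
the flux of $a_3$ tends to zero.

After dilation by $\kappa$, all cycles in $\cK\setminus\Z a_3$ have flux of
length at least $\kappa/2$. So Theorem~\ref{thm:catenoid} applies to a
subsequence of every sequence $t_n\to0$. The waist of the catenoid is a simple
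closed curve with bounded non-zero flux, so its class is $\pm a_3$. Its axis is
therefore vertical. Thus four roots of $P$ tend to $0$ and four tend to
$\infty$. The dilated area tends to infinity, while the part with normal at a
given distance from the vertical has bounded dilated area. Hence
\begin{equation}\label{eq:S}
	S=A\big(\diag(1,1,0)+o(1)\big).
\end{equation}
By Proposition~\ref{prop:area}, the periods $\ell_j$ of $b_j$ are the columns of
$-S(F^{-1})^T$. So $\ell_j=-A(e_j+o(1))$ for $j=1,2$.

The set $|g|=1$ consists of two waists. They cut $\Sigma$ into two pieces
$\Sigma^\pm$ of genus one. As $\int_\Sigma N\,dA=0$, both pieces have area
$A/2+o(A)$, and this is also the length of $\int_{\Sigma^+}N\,dA$. By
Lemma~\ref{lem:limit}, the waists bound disjoint embedded disks of area $o(A)$
whose interiors miss $\Sigma$. With these disks, $\Sigma^+$ becomes an embedded
torus. Its homology class is non-zero, hence primitive, as for any connected
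embedded oriented surface. The cycles of $\Sigma^+$ have intersection number
zero with $a_3$, so their periods lie in $\Z\ell_1+\Z\ell_2$. The integral of
the normal over the torus is therefore $\pm\ell_1\times\ell_2$. This gives
$A/2=(1+o(1))A^2$, that is, $A\to\frac12$.

Define the continuous function $y(t)=(Y')^{-1}(Y_{13},Y_{23})^T$. From
\eqref{eq:stress} and \eqref{eq:S},
\begin{equation}\label{eq:Y}
	Y'\to\tfrac12I,\qquad y(t)=o(1/t).
\end{equation}

\smallskip\noindent\emph{Step 2: The limit of the theta function.}
Take any sequence $t_n\to0$ and any $m=m_n\in\Z^2$ such that $y(t_n)-m_n$ is
bounded. Replace $a_j$ by $a_j+m_ja_3$ for $j=1,2$, and $b_3$ by
$b_3-m_1b_1-m_2b_2$. This preserves $\Omega'$ and replaces $y$ by $y-m$. Since
$m=o(1/t)$, in the new basis
\begin{equation}\label{eq:Q}
	Q'\to I,\qquad\nu:=(Q_{13},Q_{23})^T/Q_{33}=m+o(1).
\end{equation}
By adding $a$-cycles to the $b$-cycles we keep $\re\Omega$ bounded. Along a
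subsequence, $\delta$ and $\epsilon$ are constant, $\Omega'\to\Omega'_\infty$,
and $z:=(\Omega_{13},\Omega_{23})^T\to z_\infty$.

The number $(Y^{-1})_{33}$ is the energy of the harmonic form Poincar\'e dual to
$a_3$. It tends to zero, because $a_3$ is the core of annuli whose moduli tend
to infinity. Hence $Y_{33}\to\infty$ and
$s:=\exp(\pi i\Omega_{33}+2\pi i\epsilon_3)\to0$.

Let $p_1,\dots,p_4$ be the branch points with $|g|<1$. The half period $e_3/2$
of $a_3$ is the class of $p_1+\dots+p_4-2L$. Since
$h^0(p_1+p_2+p_3-p_4)=0$, we have $\theta(e_3/2,\Omega)\ne0$, which forces
$\delta_3=0$. For $x\in\C^2$ we can therefore write
\begin{equation}\label{eq:fourier}
	\theta\big((x,x_3),\Omega\big)
	=\sum_{k\in\Z}s^{k^2}e^{2\pi ikx_3}\,\vartheta(x+kz),
\end{equation}
where $\vartheta=\vartheta(\cdot,\Omega')$ is an even theta function of genus
two. In particular,
\begin{equation}\label{eq:expand}
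\begin{aligned}
	\theta(0)&=\vartheta(0)+O(s),&
	(H_{13},H_{23})^T&=4\pi is\big(\nabla\vartheta(z)+O(s^3)\big),\\
	H'&=\nabla^2\vartheta(0)+O(s),&
	H_{33}&=-8\pi^2s\big(\vartheta(z)+O(s^3)\big).
\end{aligned}
\end{equation}

The limit $\vartheta_\infty$ is even and vanishes at $0$, so its divisor is
singular there. In genus two this means that the abelian surface is a product,
and that the divisor consists of the two factors, which meet transversally and
only at $0$. So $\nabla^2\vartheta_\infty(0)\ne0$, and it is a multiple of $I$
by Proposition~\ref{prop:area} and \eqref{eq:Q}. In the coordinates
$\xi=x_1+ix_2$ and $\eta=x_1-ix_2$, the factors are thus the images of the lines
$\xi=0$ and $\eta=0$.

If a lattice vector $l+\Omega'_\infty n$ lies on one of these lines, then
\eqref{eq:Y} gives $(\re\Omega'_\infty)n\equiv\frac12(n_2,n_1)^T$ modulo $\Z^2$.
Such vectors generate the lattice. After adjusting the $b$-cycles we therefore
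have
\[
	\Omega'_\infty=\frac12\begin{pmatrix}i&1\\1&i\end{pmatrix}.
\]
Now $\vartheta_\infty$ vanishes simply along the lines $\xi\in\Z[i]$ and
$\eta\in\Z[i]$, and nowhere else. We claim that
\begin{equation}\label{eq:product}
	\vartheta_\infty=\mathrm{const}\cdot\sigma(\xi)\sigma(\eta)e^{-\pi\xi\eta}.
\end{equation}
Indeed, the quotient of the two sides is a theta function without zeros, hence
the exponential of a quadratic polynomial. The right side is even and
$\Z^2$-periodic, and the left side is even and $\Z^2$-periodic up to sign. So
the quotient is constant. This also shows that $\delta=0$.

\smallskip\noindent\emph{Step 3: The position of the necks.}
Since $H$ is a non-zero multiple of $Q$, we have
\begin{equation}\label{eq:ratio}
	(H_{13},H_{23})^T=H_{33}\,\nu,\qquad H_{33}\neq0,\qquad\nu\in\R^2 .
\end{equation}
Suppose that $|y(t_n)|\to\infty$, so that $|\nu|\to\infty$. By
\eqref{eq:expand} and \eqref{eq:ratio}, $\vartheta_\infty(z_\infty)=0$, and
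$\nabla\vartheta_\infty(z_\infty)$ is a complex multiple of a real vector. At a
smooth point of the divisor, the gradient is a non-zero multiple of $(1,\pm i)$.
So $z_\infty$ is a singular point, that is, a lattice point. Consequently the
distance from $y(t_n)$ to $\Z^2$ tends to zero.

A continuous path in $\R^2$ cannot tend to infinity while its distance to $\Z^2$
tends to zero. Hence there is a sequence $t_n\to0$ along which $y$ is bounded.
We fix this sequence and take $m=0$. Then $\nu\to0$, and \eqref{eq:ratio} gives
$\nabla\vartheta_\infty(z_\infty)=0$.

We claim that $\vartheta_\infty(z_\infty)\ne0$. Otherwise $z_\infty$ is a
lattice point. With another constant $m$ and other $b$-cycles we then have
$z\to0$, while $\nu$ stays bounded. As $\vartheta$ is even and $\theta(0)=0$,
the series \eqref{eq:fourier} gives $\vartheta(0)=O(|z|^2)$, and then
\[
	H_{33}=O(|s||z|^2),\qquad
	(H_{13},H_{23})^T=4\pi is\big(\nabla^2\vartheta_\infty(0)+o(1)\big)z .
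\]
This contradicts \eqref{eq:ratio}.

So $z_\infty$ is a critical point of $\log\vartheta_\infty$. By
\eqref{eq:product}, its coordinates satisfy $\zeta(\xi)=\pi\eta$ and
$\zeta(\eta)=\pi\xi$, and the Hessian determinant in these coordinates is
$\wp(\xi)\wp(\eta)-\pi^2$. Proposition~\ref{prop:square} shows that the critical
point is non-degenerate and that $2\re z_\infty\in\Z^2$.

\smallskip\noindent\emph{Step 4: Local uniqueness.}
Regard $(\Omega',z,s)\in\C^6$ as independent variables in \eqref{eq:fourier}. By
\eqref{eq:expand}, the map
\[
	\Psi=\Big(\theta(0),\ \frac{H_{12}}{H_{11}},\ \frac{H_{22}}{H_{11}},\
	\frac{H_{13}}{H_{33}},\ \frac{H_{23}}{H_{33}},\ \frac{H_{33}}{H_{11}}\Big)
\]
is holomorphic near $(\Omega'_\infty,z_\infty,0)$. We show that its differential
there is invertible. The last component vanishes on $s=0$ and has non-zero
derivative in $s$. On $s=0$, the fourth and fifth components equal
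$\nabla\log\vartheta(z)/(2\pi i)$, whose derivative in $z$ is invertible. The
first three components depend only on $\Omega'$ when $s=0$, and it remains to
examine them.

By the heat equation, $\vartheta(0,\Omega')$ has non-zero differential at
$\Omega'_\infty$. Near this point its zero set is the smooth quadric
\[
	\Omega_{11}\Omega_{22}-\Omega_{12}^2+\Omega_{12}=0 .
\]
Indeed, on the quadric the symplectic pair $\Omega'e_1$, $\Omega'e_2-e_1$ spans
a complex line. So the abelian surface is a product, and exactly one even theta
constant vanishes. By continuity it is $\vartheta(0)$. On the quadric, the heat
equation now gives
\[
	H_{11}:2H_{12}:H_{22}=\Omega_{22}:(1-2\Omega_{12}):\Omega_{11}.
\]
The tangent plane at $\Omega'_\infty$ is $d\Omega_{11}+d\Omega_{22}=0$. On it,
the second and third components of $\Psi$ have the independent differentials
$-d\Omega_{12}/\Omega_{22}$ and $2\,d\Omega_{11}/\Omega_{22}$. Hence $\Psi$ is
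injective near $(\Omega'_\infty,z_\infty,0)$.

Let $D$ be the symmetric integer matrix with zero diagonal, $D_{12}=1$ and
$(D_{13},D_{23})^T=2\re z_\infty$. The involution $\Omega\mapsto D-\bar\Omega$
sends $s$ to $\bar s$ and fixes $(\Omega'_\infty,z_\infty,0)$. Since $\delta=0$
and $n^TDn$ is even,
\[
	\theta(x,D-\bar\Omega)=\overline{\theta(-\bar x,\Omega)} .
\]
So the involution changes $\Psi$ into $\bar\Psi$. But $\Psi$ is real at our
surfaces, where $\theta(0)=0$ and $H$ is a multiple of $Q$. By injectivity,
$\Omega=D-\bar\Omega$ for large $n$.

This says that the conjugate curve $\bar C$, with the basis $(a,Da-b)$, has the
same period matrix as $C$. By Torelli's theorem, every isomorphism between the
polarized Jacobians of hyperelliptic curves is induced by an isomorphism of the
curves. So $C$ has an antiholomorphic automorphism $\jmath$ with
$\jmath^*\omega=-\bar\omega$. Then $\jmath^*\Phi=\bar\Phi$, and $\jmath$ acts on
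$\Sigma$ as an orientation reversing translation. Thus $\Sigma$ is a Meeks
surface, a contradiction.
\end{proof}

\section{Intersection with the Meeks Family}\label{sec:meeks}

We can now combine the last two sections. For the basic properties of
semianalytic sets we refer to \cite{bm}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The dimension of $\cT$ was found in Theorem~\ref{thm:open}. A component $\cN$ of
$\cT\setminus\cM$ is semianalytic in $\cP$, of dimension $9$. Its frontier
$\overline\cN\setminus\cN=\overline\cN\cap\cM$ is therefore semianalytic, of
dimension at most $8$. Suppose that it is empty or has dimension at most $7$.
Then its preimage $Z$ in $\cE$ is a countable union of manifolds of dimension at
most $7$.

Mark a surface in $\cN$ so that its flux matrix has positive determinant. Choose
a piecewise linear path $F_0\colon(0,1]\to GL_3(\R)$ such that $F_0(1)$ is this
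matrix and $F_0(t)=\diag(1,1,t)$ for small $t$. For all small real matrices
$\Xi$, the path
\[
	F(t)=F_0(t)+t^3\Xi
\]
stays in $GL_3(\R)$, and by Theorem~\ref{thm:open} $F(1)$ is the flux matrix of
a surface in $\cN$. The path meets $\cF(Z)$ only if
$\Xi=t^{-3}(\cF(x)-F_0(t))$ for some $(t,x)\in(0,1]\times Z$. Such matrices
depend on at most $8$ parameters, so they form a null set in $\R^9$.

For a small $\Xi$ outside this set, Corollary~\ref{cor:lift} gives a lift of $F$
in $\cN$. This contradicts Theorem~\ref{thm:ray}. Hence $\overline\cN\cap\cM$
has dimension $8$.

Since $\cM$ is connected and meets the closure of every component of its
complement, $\cT$ is connected. Being a real analytic set, it is path connected.
\end{proof}

\begin{remark}
The surfaces in $\oH$ are non-Meeks in the stronger sense that their branched
values are not antipodal. This holds on a dense open subset of every $\cN$.

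Indeed, if $P\in\cN$ has antipodal roots, then $P=cP_0$ with $P_0\in\cM$ and
$c\notin\R$. As $P_0$, $-P_0$ and $P$ all lie in $\cT$, the complex period
lattice of $P_0$ has rank three in each of $i\R^3$, $\R^3$ and $(1+i\mu)\R^3$,
for some real $\mu\ne0$. So the Jacobian is isogenous to the cube of
$\C/(\Z+i\mu\Z)$. Such curves form at most countably many 1-parameter families,
and each curve has only finitely many antipodal configurations up to rotation.
These polynomials $P$ therefore depend on at most $1+3+2<9$ parameters.
\end{remark}

\section{Revisiting the oH Family}\label{sec:oH}

In this last section we prove Theorem~\ref{thm:oH}. Let $|\alpha|<\beta<\tau$,
which is the case $a<b$ of \cite{oH}. Define
\[
	\gamma(x)=\sqrt{\frac{x+\alpha}{x-\beta}},\qquad
	d\mu=\frac{dx}{\sqrt{(\tau^2-x^2)(x^2+4)}},
\]
where $\gamma$ is holomorphic outside $[-\alpha,\beta]$ and $\gamma(\infty)=1$.
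Let $I_1,I_2,I_3$ be the integrals of $|\gamma|\,d\mu$ over $(-\tau,-\alpha)$,
$(-\alpha,\beta)$ and $(\beta,\tau)$. Let $J_1,J_2,J_3$ be those of
$|\gamma|^{-1}d\mu$. The period condition of $\oH$ is
\begin{equation}\label{eq:period}
	\frac{I_1+I_3}{J_1+J_3}=\frac{I_2}{J_2},
\end{equation}
and it has a solution $\tau$ for each $(\alpha,\beta)$ by
\cite[Theorem 4.1]{oH}. So Theorem~\ref{thm:oH} follows from the implicit
function theorem and the next proposition.

\begin{proposition}
The derivative in $\tau$ of the left side of \eqref{eq:period} is positive, and
that of the right side is negative.
\end{proposition}

\begin{proof}
We write each side as a weighted mean. When the weight varies, the derivative of
the mean of a fixed function is its covariance with the logarithmic derivative
of the weight. Two increasing functions have non-negative covariance, and it is
positive if both increase strictly.

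For the left side, apply Cauchy's theorem to $\gamma^{\pm1}d\mu$ on the upper
half plane slit along $[2i,i\infty)$. These forms are positive on
$(-\tau,-\alpha)$ and $(\beta,\tau)$, and imaginary on the rest of the real
axis. Hence $I_1+I_3$ and $J_1+J_3$ are the two integrals
\[
	2\int_2^\infty\frac{\re\big(\gamma(iy)^{\pm1}\big)\,dy}
	{\sqrt{(\tau^2+y^2)(y^2-4)}} .
\]
Now $\re\gamma=|\gamma|^2\re(\gamma^{-1})>0$. So their quotient is a mean of the
strictly increasing function
$|\gamma(iy)|^2=\sqrt{(y^2+\alpha^2)/(y^2+\beta^2)}$. The logarithmic derivative
of the weight in $\tau$ is $-\tau/(\tau^2+y^2)$, which also increases strictly
with $y$. This proves the first claim.

For the right side, put $\lambda=\frac14+\tau^{-2}$ and
\[
	k_\pm(v)=\int_{-\alpha}^\beta\frac{|\gamma(x)|^{\pm1}}{1-vx^2}\,dx,
	\qquad v<\beta^{-2}.
\]
We use the identity
\[
	\frac1{\sqrt{pq}}
	=\frac1\pi\int_0^1\frac{du}{\big((1-u)p+uq\big)\sqrt{u(1-u)}}
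\]
with $p=1+x^2/4$ and $q=1-x^2/\tau^2$. It shows that $I_2$ and $J_2$ are the two
integrals
\[
	\frac1{2\pi\tau}\int_0^1\frac{k_\pm(\lambda u-\frac14)}{\sqrt{u(1-u)}}\,du .
\]
For $r>\beta$, Cauchy's formula gives
$k_\pm(r^{-2})=\pm\frac{\pi r}2\big(\gamma(r)^{\pm1}-\gamma(-r)^{\pm1}\big)$.
The quotient of these two values is $\gamma(r)\gamma(-r)$. By analytic
continuation,
\[
	h(v):=\frac{k_+(v)}{k_-(v)}=\sqrt{\frac{1-\alpha^2v}{1-\beta^2v}}
\]
for all $v<\beta^{-2}$, and $h'>0$. So $I_2/J_2$ is the mean of
$h(\lambda u-\frac14)$ with the weight $k_-(\lambda u-\frac14)/\sqrt{u(1-u)}$.

On $[0,\lambda]$, the function $\phi(s)=k_-(s-\frac14)$ is a power series with
non-negative coefficients. Hence $s\phi'(s)/\phi(s)$ is increasing. So the
logarithmic derivative of the weight in $\lambda$ increases with $u$. The
derivative of $I_2/J_2$ in $\lambda$ is therefore the sum of the positive mean
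of $uh'$ and a non-negative covariance. As $d\lambda/d\tau<0$, the second claim
follows.
\end{proof}

\end{document}
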